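# Online Metric TSP Has a Constant Competitive Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** Points of a metric space arrive one at a time, and each must be inserted into a tour without reordering the earlier points. The best known competitive ratio has been $O(\log n)$ since 1977. We give a deterministic algorithm with a constant ratio. It rests on a structural theorem: every sequence of points can be embedded online, without contraction, into a growing tree whose length is within a constant factor of the minimum spanning tree.

We also obtain a constant ratio when each point must be placed irrevocably in an array of $n^{1+\varepsilon}$ cells, for any fixed $\varepsilon>0$. With $n^{1+o(1)}$ cells, we show that a constant ratio is impossible even with randomization. This answers the three closing questions of Azar, Panigrahi and Vardi (2026).

## 1. Introduction

Points $x_1,\dots,x_n$ of a metric space $(M,d)$ arrive online, and the algorithm must put them in a linear order. The *cost* of an order is the sum of the distances between consecutive points, and $\mathrm{opt}$ is the least possible cost. Closing the path into a tour changes its cost by a factor of at most two. There are two models.

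- In the **insertion model**, a new point may be inserted anywhere in the current order. The relative order of earlier points cannot change.
- In the **array model** [3], the algorithm knows $n$ and has an array of $m\ge n$ cells. Each point is placed irrevocably in an empty cell, and the occupied cells give the order. For $m\ge 2^n$ this is equivalent to the insertion model.

Unless stated otherwise, the algorithm does not know $\mathrm{opt}$. We write $X_t=\{x_1,\dots,x_t\}$ and let $\mathrm{MST}(X_t)$ be the weight of a minimum spanning tree, so $\mathrm{MST}(X_n)\le\mathrm{opt}$. Logarithms are binary.

### Previous results

Rosenkrantz, Stearns and Lewis [13] proved that inserting each point at the cheapest position is $O(\log n)$-competitive. That rule has ratio $\Omega(\log n/\log\log n)$ even in the plane [5, 8]. The bound $O(\log n)$ also follows from online Steiner tree algorithms, for which it is tight [11]. No ratio $o(\log n)$ was known for any algorithm.

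The array model generalizes online sorting [2], which is the case $M=\mathbb R$. For $m=n$ the optimal ratio is $\Theta(\sqrt n)$ [2, 3, 9]. For $m=(1+\delta)n$, Azar, Panigrahi and Vardi [7] and, independently, Aamand et al. [1] obtained the ratio $O(\log^3 n/\delta)$, or $O(\log^2 n/\delta)$ if $\mathrm{opt}$ is known. Both build on the result of [6] for the line. For $m=n^{1+\varepsilon}$ with $\varepsilon=\Omega(\log\log n/\log n)$, every deterministic algorithm has ratio $\Omega(1/\varepsilon)$ [7].

The paper [7] closes with three questions:

1. Can $O(\log n)$ be improved, even with unlimited space?
2. Does space $n^{1+\varepsilon}$ allow a constant ratio?
3. Does the lower bound hold for randomized algorithms?

### New results

The answer to all three is yes. Put $C_0=3\cdot10^{11}$; we have not tried to optimize this constant.

**Theorem 1 (insertion).** There is a deterministic algorithm in the insertion model whose closed tour has length at most $2C_0\,\mathrm{MST}(X_t)$ at every time $t$. It works in every metric space, runs in polynomial time, and needs no advance knowledge of the space or of $n$.

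A *metric tree* is a finite tree whose edges are real segments, with all points of the segments included. Its total length is denoted $|T|$ and its path metric $d_T$.

**Theorem 2 (online tree embedding).** A deterministic online algorithm maintains metric trees $T_1\subseteq T_2\subseteq\cdots$ and assigns each $x_t$ a permanent image $\varphi(x_t)\in T_t$. Each step attaches at most one pendant segment, and for every $t$,
$$d_{T_t}(\varphi(x),\varphi(y))\ge d(x,y)\quad(x,y\in X_t),\qquad |T_t|\le C_0\,\mathrm{MST}(X_t).$$

The construction also maintains a constant-competitive spanning tree in which every arrival either adds a leaf or subdivides an edge. This strengthens the theorem of Gu, Gupta and Kumar [10], who achieve a constant ratio using one unrestricted edge swap per arrival.

**Theorem 3 (arrays).** For all $\varepsilon,\delta\in(0,1]$, possibly depending on $n$, there is a deterministic algorithm that uses at most $n+\delta n^{1+\varepsilon}$ cells and has ratio $O(\delta^{-1}\varepsilon^{-3})$. If $\mathrm{opt}$ is known, the ratio is $O(\delta^{-1}\varepsilon^{-2})$.

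The array bounds of [1, 7] are the case $\varepsilon=1/\log n$.

**Theorem 4 (lower bound).** For all $m\ge n\ge2$, every randomized algorithm in the array model has ratio at least
$$\frac1{32}\left\lfloor\frac{\log(n/2)}{\log(72m/n)}\right\rfloor,$$
even on the real line and against an oblivious adversary.

For $m\ge2n$, put $\kappa=1+\log n/\log(m/n)$. Theorem 4, and Theorem 3 with $\delta=1/2$, place the optimal ratio between $\Omega(\kappa)$ and $O(\kappa^3)$. In particular, **a constant ratio is achievable if and only if $m\ge n^{1+\Omega(1)}$**, with or without randomization.

### Ideas and their sources

Connecting each point to its nearest predecessor loses a logarithmic factor because it can pay for the same nearly straight stretch of the optimum at every scale. On such a stretch, however, the distance from a fixed point is a good coordinate. We can therefore buy one segment in advance and place later points on it by that coordinate. A point fails to fit only where the optimum bends or branches, and we charge each failure to the length that this consumes.

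The distinction between straight and bent parts is inspired by the analyst's traveling salesman theorem of Jones [12] and by Schul's dimension-free version [14]. We use no result from that theory. The array algorithm uses a hierarchy of bins similar to the resource controller of Afek, Awerbuch, Plotkin and Saks [4], together with doubling as in [6, 7]. The lower bound adapts the epochs and phases of [7], replacing their adaptive stopping rule by a random one.

## 2. The algorithm

We assume that the points are distinct. A repeated point gets the image of its earlier copy and is placed next to that copy in the tour. Balls $B(x,r)$ are closed. Set $\theta=10^{-6}$.

The first point is the root. Every later point becomes either a *hub* or a member of a *track* belonging to an earlier hub. For a hub $p$, let $u_p$ be a nearest point among **all** points that arrived before $p$, and put
$$r_p=d(p,u_p),\qquad \rho_p=\theta r_p.$$
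The first member of a track is its *leader*. The tracks of $p$ must obey three rules.

- **(R1)** Each member lies in $B(p,\rho_p)$ and is within $\rho_p/60$ of its leader.
- **(R2)** There are at most $1000$ tracks, and their leaders are pairwise more than $\rho_p/60$ apart.
- **(R3)** Any two members $x,y$ of one track satisfy $d(x,y)\le2\,|d(p,x)-d(p,y)|$.

> **Algorithm.** When $x$ arrives, add it to an existing track, or make it the leader of a new track of an existing hub, if this can be done without violating the rules. Choose arbitrarily if there are several ways. Otherwise make $x$ a hub, with no tracks yet.

**The metric tree.** For a new hub $p$, attach a segment of length $r_p$ at $\varphi(u_p)$ and map $p$ to its far end. For a new track of $p$, attach a segment of length $2\rho_p$ at $\varphi(p)$. Map each member $x$ of the track to the point of this segment at distance $2d(p,x)$ from $\varphi(p)$.

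The main work is the following bound, proved in Section 3.

**Proposition 5.** On every input $X$, we have $\sum_{p\text{ hub}}r_p\le2\cdot10^{11}\,\mathrm{MST}(X)$.

**Proof of Theorems 1 and 2.** Applying Proposition 5 to the prefix $X_t$ gives
$$|T_t|\le(1+2000\theta)\sum_p r_p\le C_0\,\mathrm{MST}(X_t).$$

Define a spanning tree $S_t$ on $X_t$ as follows. It contains the edge $pu_p$ for each hub $p$. For each track of $p$, it contains the path that starts at $p$ and visits the members in increasing order of distance from $p$. These distances are distinct by (R3).

Each edge of $S_t$ corresponds to an arc of $T_t$, and these arcs have disjoint interiors. By construction and (R3), each arc is at least as long as its edge. Thus $S_t$ has weight at most $|T_t|$, and the triangle inequality along paths of $S_t$ shows that $\varphi$ does not contract distances. This proves Theorem 2.

Each arrival adds a leaf to the spanning tree or subdivides one edge. Maintain a closed walk from $x_1$ that traverses every edge of $S_t$ twice. If $x$ is a new leaf at $u$, replace one occurrence of $u$ by $u,x,u$. If $x$ subdivides an edge, insert $x$ into both traversals of that edge.

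Order the points by their first occurrences in the walk. Neither update changes the relative order of old points. By the triangle inequality, the resulting tour has length at most $2|T_t|$. All steps take polynomial time. ∎

## 3. Bounding the cost of the hubs

Embed $X$ isometrically in $\ell_\infty^n$ by $x\mapsto(d(x,x_i))_{i\le n}$, and write $d$ for the distance there. Draw the edges of a minimum spanning tree as straight segments, and let $\Gamma$ be their union. This is a compact connected set containing $X$. The segments may cross or overlap.

A *cover* is a finite indexed family of nonempty compact sets, called *pieces*, whose union is $\Gamma$. Each piece $C$ has a weight $w(C)$ and is of one of two kinds.

- A *raw* piece is a segment of length at most $\theta^2\min_q r_q$, where $q$ ranges over the hubs. Its weight is twice its length.
- A *merged* piece is labeled by a hub $q$ and is contained in $B(q,2\rho_q)$. Its weight is its diameter.

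In both cases $w(C)\ge\operatorname{diam}C$. The weight of a family of pieces is the sum of their weights. Set $\eta=10^{-5}$.

**Lemma 6 (merging).** Let $p$ be a hub, and take a cover in which every label arrived after $p$. There is a nonempty family $\mathcal F$ of pieces, all contained in $B(p,2\rho_p)$, such that
$$w(\mathcal F)\ge\operatorname{diam}\Big(\bigcup\mathcal F\Big)+\eta\rho_p.$$

**Proof of Proposition 5 from Lemma 6.** Cut the edges of the spanning tree into raw pieces. This cover has weight $2\,\mathrm{MST}(X)$. Process the hubs in reverse order of arrival. At hub $p$, replace the family given by Lemma 6 by its union, as a merged piece labeled $p$. The total weight drops by at least $\eta\theta r_p$ and remains nonnegative. Hence $\eta\theta\sum_p r_p\le2\,\mathrm{MST}(X)$. ∎

### Proof of Lemma 6

Rescale so that $\rho_p=1$, and write $h(x)=d(p,x)$. Suppose for a contradiction that every nonempty family $\mathcal F$ of pieces contained in $B(p,2)$ satisfies
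$$w(\mathcal F)<\operatorname{diam}\Big(\bigcup\mathcal F\Big)+\eta.\tag{1}$$
We will find a ball in which the cover is almost a straight path, with very little excess weight. We will then show that every point near the center of that ball lies close to some excess weight, and that these two facts are incompatible.

**Step 0: small pieces and chains.** Suppose a piece labeled $q$ meets $B(p,2)$. Since $q$ arrived after $p$,
$$r_q\le d(p,q)\le2+2\theta r_q,$$
so $r_q\le2.5$. The piece therefore has diameter at most $4\theta r_q\le\eta$. Raw pieces have length at most $\theta^2r_p=\theta$. Thus:

> Every piece meeting $B(p,2)$ has diameter at most $\eta$. If it is merged, each of its points is within $\eta$ of its label.

A *chain* is a sequence of distinct pieces $C_1,\dots,C_\ell$, with $\ell\ge1$, together with points $z_0,\dots,z_\ell$ such that $z_{i-1},z_i\in C_i$. The diameter of its union is at most its weight.

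For $x\in\Gamma$ and $0<t\le1$, an *escape chain from $x$ of radius $t$* is a chain with
$$z_0=x,\qquad d(x,z_i)<t\ \ (i<\ell),\qquad d(x,z_\ell)\ge t.$$
Its weight is at least $t$, and each of its pieces contains a point at distance less than $t$ from $x$.

Escape chains always exist. Since $\operatorname{diam}\Gamma\ge r_p>2$, some point of $\Gamma$ is at distance at least $t$ from $x$. The intersection graph of the pieces is connected, because they form a finite closed cover of a connected set. Take a shortest path in this graph from a piece containing $x$ to a piece containing a point at distance at least $t$ from $x$.

**Step 1: nearby hubs have conflicts.** Take an escape chain of radius $1/180$ from each leader of a track of $p$. These chains lie in $B(p,2)$. No two share a piece, since by (R2) a shared piece would have diameter greater than $1/180$. By (1), the number of leaders is less than $180(4+\eta)<1000$. So the limit on the number of tracks of $p$ is never reached.

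Let $Q$ be the set of hubs in $B(p,1)$ that arrived after $p$. When $q\in Q$ arrived, it could not start a track of $p$, so it was within $1/60$ of a leader. It could not join that leader's track either, so (R3) failed for some earlier member $y_q$. Writing $s_q=d(q,y_q)$, we have
$$|h(q)-h(y_q)|<s_q/2,\qquad r_q\le s_q\le1/30.\tag{2}$$

**Step 2: an almost straight spine.** Fix an escape chain $C_1,\dots,C_\ell$ from $p$ of radius $1$, with points $z_0=p,z_1,\dots,z_\ell$. Call it the *spine*, and let $\lambda$ be its weight. It lies in $B(p,1+\eta)$, and $1\le h(z_\ell)\le1+\eta$.

Let $a\in C_i$ and $b\in C_j$, with $i\le j$, realize the diameter of the spine. By (1), $d(a,b)>\lambda-\eta$. So the spine pieces other than $C_i,\dots,C_j$ have total weight less than $\eta$. Since $C_i$ and $C_j$ have diameter at most $\eta$, it follows that $d(p,a)+d(b,z_\ell)\le3\eta$. Therefore
$$\lambda<d(a,b)+\eta\le h(z_\ell)+4\eta\le1+5\eta.$$

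Let $z$ be the first of the points $z_i$ with $h(z_i)\ge1/2$. Then $h(z)\le1/2+\eta$. The parts of the spine before and after $z$ each have weight at least $1/2-\eta$, and hence each have weight at most $1/2+6\eta$.

Let $\mathcal G$ be the family of all pieces contained in $B(z,1/2+6\eta)$. It includes the whole spine, and (1) gives $w(\mathcal G)<1+13\eta$. Define the *excess* of a piece in $\mathcal G$ by
$$\xi(C_i)=w(C_i)-\big(h(z_i)-h(z_{i-1})\big)$$
for spine pieces, and by $\xi(C)=w(C)$ for the others. All excesses are nonnegative, and their sum is
$$\xi(\mathcal G)=w(\mathcal G)-h(z_\ell)<13\eta.\tag{3}$$
A *witness* is a chain $\mathcal W$ of pieces of $\mathcal G$ with $\xi(\mathcal W)\ge w(\mathcal W)/4$.

**Step 3: every $x\in\Gamma\cap B(z,1/4)$ is within distance $100\,w(\mathcal W)$ of some witness $\mathcal W$.**

Take a piece $C$ containing $x$. It belongs to $\mathcal G$. If it is raw, then $\xi(C)\ge w(C)-\operatorname{diam}C=w(C)/2$, so $C$ alone is a witness.

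Otherwise its label $q_0$ lies in $Q$, and $d(x,q_0)\le2\theta r_{q_0}<4s_{q_0}$. Choose $q\in Q$ to maximize
$$4s_q-d(x,q),$$
and put $s=s_q$ and $y=y_q$. The maximum is positive, so $d(x,q)<4s$. By (2),
$$B(q,2s)\subseteq B(x,6s)\subseteq B(z,0.45).$$
Hence every piece meeting $B(q,2s)$ belongs to $\mathcal G$.

We claim that every such piece has diameter less than $s/100$. A raw piece has diameter at most $\theta^2r_q\le\theta^2s$. For a merged piece with label $q'$, we have $h(q')\le h(z)+0.45+\eta<1$, so $q'\in Q$. The choice of $q$ then gives
$$4r_{q'}\le4s_{q'}\le4s+d(q,q')\le6s+2\theta r_{q'}.$$
Thus $r_{q'}\le2s$, and the piece has diameter at most $8\theta s$. This proves the claim.

There are now two cases.

*Case A: some $v\in\{q,y\}$ is at distance at least $s/20$ from every spine piece.* Take an escape chain $\mathcal W$ from $v$ of radius $s/20$. Its pieces meet $B(q,2s)$, so they belong to $\mathcal G$, and none is a spine piece. Hence $\xi(\mathcal W)=w(\mathcal W)\ge s/20$. So $\mathcal W$ is a witness, and $d(x,v)\le5s\le100\,w(\mathcal W)$.

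*Case B: both $q$ and $y$ are within $s/20$ of spine pieces.* By the claim, there are spine points $z_i,z_j$ within $s/20+s/100<s/16$ of $q,y$ respectively. By (2),
$$d(z_i,z_j)\ge7s/8,\qquad |h(z_i)-h(z_j)|\le5s/8.$$
Let $\mathcal W$ be the part of the spine between these two points. Then $w(\mathcal W)\ge7s/8$, and
$$\xi(\mathcal W)\ge w(\mathcal W)-5s/8\ge\tfrac27\,w(\mathcal W).$$
So $\mathcal W$ is a witness, and $d(x,z_i)\le5s\le100\,w(\mathcal W)$.

**Step 4: the contradiction.** We use a Vitali covering argument. Go through the witnesses in order of nonincreasing weight, and select each one that shares no piece with those already selected. By (3), the selected witnesses have total weight at most $52\eta$.

Every witness shares a piece with a selected witness of at least the same weight. By Step 3, every point of $\Gamma\cap B(z,1/4)$ is therefore within $101\,w(\mathcal W)$ of some selected witness $\mathcal W$. This neighborhood of $\mathcal W$ has diameter at most $203\,w(\mathcal W)$. So $\Gamma\cap B(z,1/4)$ is covered by sets whose diameters sum to at most
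$$203\cdot52\,\eta<1/4.$$
But $\Gamma$ is connected, so the $1$-Lipschitz function $d(z,\cdot)$ maps $\Gamma\cap B(z,1/4)$ onto $[0,1/4]$. The diameters must then sum to at least $1/4$, a contradiction. ∎

This completes the proofs of Theorems 1 and 2.

## 4. From trees to arrays

By Theorem 2, it suffices to solve the array problem on a *growing tree*. The tree starts as a single root. At each step, either a pendant segment is attached or an *item* arrives at a point of the current tree. Items must be placed in the array on arrival, and cost is measured in the tree metric.

**Lemma 7.** Let $k,H\ge1$ be integers and put $N=2^H$. Suppose an upper bound $L>0$ on the final length of the tree is known. There is a deterministic online algorithm that places any number $n$ of items within the first $n+48kN^{1+1/k}$ cells, at cost $O\big(L(k^2+kn/N)\big)$.

We divide the tree into nested clusters, and each cluster keeps a bin of free cells. Bin sizes grow slightly faster than cluster diameters, which makes refills cheap. Delivering the first bin to each cluster separately would cost a logarithmic factor, so clusters inherit their first bins from their parents whenever possible.

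Rescale so that $L=N/2$.

### 4.1 Clusters

The *depth* of a point is its distance from the root. For $0\le j\le H$, the level-$j$ *slabs* are the depth intervals $[i2^j,(i+1)2^j)$, for integers $i\ge0$.

All points in the slab $i=0$ form one level-$j$ *cluster*. For $i\ge1$, two points of the slab are in the same cluster if they have the same ancestor at depth $(i-1)2^j$. That ancestor is the cluster's *anchor*.

A level-$j$ cluster has diameter at most $2^{j+2}$. There is one cluster at level $H$. Every other cluster is contained in a cluster one level higher, its *parent*.

Let $c_j$ be the final number of level-$j$ clusters. Each level-$j$ anchor starts a downward path of length $2^j$, and these paths have disjoint interiors. Hence $c_j\le1+L/2^j$, and there are at most $H+1+2L\le2N$ clusters in total.

Think of each new segment as growing continuously. A cluster $K$ is *born* when its first point $x_K$ appears. This point has the smallest depth in the slab of $K$.

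A child of $K$ is *upper* or *lower* according to whether it lies in the shallower or deeper half of that slab. The first-born upper child $K^+$ and the first-born lower child $K^-$ are the *heirs* of $K$. If $K$ has positive level, then $K^+$ is born together with $K$, and $x_{K^+}=x_K$. The lower heir may not exist. A cluster that is not an heir is a *founder*; in particular, the level-$H$ cluster is a founder.

**Claim 8.** $\displaystyle\sum_{F\text{ founder}}2^{\operatorname{level}(F)}\le3N$.

*Proof.* For $j\ge1$, let $a_j$ count the level-$j$ clusters with no lower child. There are $c_j-2c_{j+1}+a_{j+1}$ founders at each level $j<H$, and $c_H$ at level $H$. The sum therefore telescopes to
$$c_0+\sum_{j=1}^H2^{j-1}a_j.$$
Clusters containing the root contribute at most $N$ to the last sum.

For any other cluster counted by $a_j$, the distance from its anchor to the anchor's deepest descendant lies in $[2^j,\tfrac32\cdot2^j)$. Decompose the final tree into downward paths by taking a path from the root to a deepest leaf and recursing on the subtrees hanging from it. Each anchor lies on a path that ends at one of its deepest descendants. Assign it to that path.

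The depths of level-$j$ anchors are multiples of $2^j$. So a path of length $\ell$ is assigned at most one of the anchors counted by $a_j$, and none unless $2^j\le\ell$. Its total contribution is at most $\ell$. The whole sum is thus at most $(1+L)+N+L\le3N$. ∎

For the analysis, define a sequence $P(K)$ of points of $K$ in the final tree. At level $0$ it is the single point $x_K$. At higher levels it is $P(K^+)$, followed by $P(K^-)$ if $K^-$ exists. It starts at $x_K$. Let $|P(K)|$ be the sum of the distances between its consecutive points.

**Claim 9.** $\displaystyle\sum_{F\text{ founder}}|P(F)|\le34N$.

*Proof.* The sum has one term for each cluster $K$ with a lower heir. That term is $d_T(y,x)$, where $y$ is the last point of $P(K^+)$ and $x=x_{K^-}$.

Let $j$ be the level of $K$. The depth $t$ of $x$ is the midpoint of the slab of $K$. Let $x'\in K$ be the ancestor of $x$ at depth $t-1$, and let
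$$K=K_j\supseteq K_{j-1}\supseteq\dots\supseteq K_0$$
be the clusters containing $x'$. Then $K_{j-1}$ is an upper child, each subsequent cluster is a lower child, and the slabs of $K_{j-1},\dots,K_0$ all end at $t$.

Take the least $i\le j$ such that $K_{j-1},\dots,K_i$ are all heirs, a condition that is vacuous for $i=j$. By the definition of $P$, we have $y\in K_i$. Hence $d_T(y,x)\le1+2^{i+2}$.

If $i=0$, the term is at most $5$. Otherwise $F=K_{i-1}$ is a founder, and the term is at most $1+8\cdot2^{\operatorname{level}(F)}$. The founder $F$ determines $K$: its slab ends at $t$, and $t$ is the midpoint of only one slab. So each founder is used at most once, and the total is at most $5\cdot2N+8\cdot3N$. ∎

### 4.2 Allocating cells

Put
$$s_j=2^{j+\lfloor j/k\rfloor},\qquad g=\lceil\log(2k)\rceil.$$
A level-$j$ *bin* is an interval of $s_j$ cells. A level-$j$ *kit* is an interval consisting of a level-$j$ bin followed, if $j>0$, by two level-$(j-1)$ kits. Its size is
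$$\sum_{i\le j}2^{j-i}s_i=2^j\sum_{i\le j}2^{\lfloor i/k\rfloor}\le2ks_j\le s_{j+g}.$$

Every cluster has a current bin of its own level. The array as a whole belongs to a *reservoir* located at the root.

A *type-$j$ request at a point $x$* asks for an interval of $s_j$ cells. It is served as follows.

- If $j\ge H$, the reservoir hands out its leftmost $s_j$ unallocated cells.
- If $j<H$, the level-$(j+1)$ cluster $K$ containing $x$ hands out the leftmost $s_j$ unallocated cells of its bin. If that bin is exhausted, $K$ first obtains a new bin by a type-$(j+1)$ request at $x_K$, called a *refill*.

Since $s_j$ divides $s_{j+1}$, a bin is handed out completely before it is replaced.

An item arriving at $x$ gets its cell by a type-$0$ request at $x$.

Each cluster receives a kit at birth, and the bin at the start of that kit becomes its first bin. Simultaneous births are processed from higher levels to lower ones. An upper heir receives the first sub-kit of its parent's kit, and a lower heir receives the second. A level-$j$ founder $F$ makes a type-$(j+g)$ request at $x_F$ and uses an initial part of the interval as its kit.

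### 4.3 Proof of Lemma 7

Let $D_j$ count the type-$j$ requests made by items and founders. Let $R_j$ count all type-$j$ requests, including refills. Then $R_j=D_j$ for $j=0$ and for $j>H$. For $1\le j\le H$, every refill follows the exhaustion of a bin, so
$$R_js_j\le D_js_j+R_{j-1}s_{j-1}.$$
Consequently, for all $j$,
$$R_js_j\le\sum_{i\le j}D_is_i.\tag{4}$$

**Space.** The reservoir hands out a prefix of $\sum_{j\ge H}R_js_j\le\sum_iD_is_i$ cells. Since $2^g\le4k\le4^k$, we have $s_{j+g}\le16kN^{1/k}2^j$ for $j\le H$. By Claim 8, the prefix has at most $n+48kN^{1+1/k}$ cells.

**Cost.** The allocated intervals are nested. For each of them we recursively define a closed walk that visits its items in array order.

- For an item's cell, stay at the item.
- For a bin of $K$, start at $x_K$. For each interval handed out from the bin, from left to right, go to the location of the request, perform that interval's walk, and return. Treat the reservoir in the same way, starting at the root.
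- For the interval of a founder $F$, follow $P(F)$ and then return to $x_F$. The bins in use that make up its kit are the first bins of $F$, its heirs, their heirs, and so on. The sequence $P(F)$ visits the corresponding points $x_K$ in the order of these bins. Perform each bin's walk at its point.

The reservoir's walk visits all items in array order, so its length bounds the cost. A type-$j$ request is made within distance $2^{j+3}$ of the point from which it is served. Thus the walk has length at most
$$16\sum_jR_j2^j+2\sum_{F\text{ founder}}|P(F)|.$$
By (4) and Claim 8,
$$\sum_jR_j2^j\le\sum_iD_i2^i\sum_{j\ge i}2^{\lfloor i/k\rfloor-\lfloor j/k\rfloor}\le2k\sum_iD_i2^i\le2k(n+12kN).$$
With Claim 9, the cost is $O(kn+k^2N)$. Undoing the scaling proves the lemma. ∎

### 4.4 Proof of Theorem 3

Assume $n\ge2$. Run the algorithm of Theorem 2, and treat $x_t$ as an item at $\varphi(x_t)$. Since $\varphi$ does not contract distances, it suffices to bound the cost in the tree. Put $k=\lceil2/\varepsilon\rceil$.

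**Known $\mathrm{opt}$.** If $\mathrm{opt}=0$ or $n<96k/\delta$, place the points consecutively, at cost at most $n\cdot\mathrm{opt}$. Otherwise apply Lemma 7 with $L=C_0\,\mathrm{opt}$ and with $N$ the largest power of two not exceeding $\delta n/(48k)$. This uses at most $n+\delta n^{1+\varepsilon}$ cells and costs $O(k^2/\delta)\,\mathrm{opt}$.

**Unknown $\mathrm{opt}$.** Put
$$b=2^{\lceil(\log n)/k\rceil},\qquad A=\lceil192k/\delta\rceil,$$
so that $n^{1/k}\le b\le2n^{1/k}$. While $|T_t|=0$, place the points consecutively, at no cost. After that, *epoch $i$*, for $i\in\mathbb Z$, consists of the times $t$ with $2^{i-1}<|T_t|\le2^i$.

Divide each epoch into phases $\ell=0,1,\dots$. Phase $\ell$ handles the next $Ab^\ell$ points, or fewer if the epoch ends. Each phase starts immediately to the right of the last occupied cell. Phase $0$ places its points consecutively. Phase $\ell\ge1$ runs a fresh copy of Lemma 7 with $L=2^i$ and $N=b^\ell$, first giving it the tree built so far.

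If phase $\ell\ge1$ starts, then the preceding phase received $Ab^{\ell-1}\le n$ points. Hence $\ell\le k$ and $N^{1/k}\le b$. The number of cells that phase $\ell$ leaves empty is therefore at most
$$48kb^{\ell+1}\le192k\,n^{2/k}\,b^{\ell-1}\le\delta n^\varepsilon\cdot Ab^{\ell-1}.$$
Charge these cells to the points of the preceding phase. Each point is charged at most $\delta n^\varepsilon$, so the total space is at most $n+\delta n^{1+\varepsilon}$.

A phase of epoch $i$ costs $O(2^i(k^2+kA))=O(2^ik^2/\delta)$, including the step that joins it to the earlier part of the array. Each epoch has at most $k+1$ phases. The sum of $2^i$ over the nonempty epochs is at most $4|T_n|\le4C_0\,\mathrm{opt}$. The total cost is $O(k^3/\delta)\,\mathrm{opt}$. ∎

## 5. The randomized lower bound

We prove Theorem 4. Put
$$D=\lfloor8m/n\rfloor+1,\qquad b=8D,\qquad k=\lfloor\log_b(n/2)\rfloor.$$
Then $72\le b\le72m/n$. We may assume $k\ge1$. Suppose for a contradiction that an algorithm has expected cost at most $c\cdot\mathrm{opt}$ on every input, where $c\le k/32$.

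A *gap* is the interval between two consecutive occupied cells. It is *long* if their indices differ by at least $D$, and *short* otherwise. There are always at most $m/D<n/8$ long gaps. We construct a random input that creates at least $n/8$ long gaps in expectation.

**The input.** In epoch $i=1,2,\dots$, let $R=4^i$. Phase $j\ge1$ of the epoch presents those points of
$$\{R(1+a/b^j):a=0,1,\dots,b^j-1\}$$
that have not yet appeared. The epoch stops after a random number $J$ of phases, chosen independently with
$$\Pr[J=j]=b^{-j}/Z\quad(1\le j\le k),\qquad Z=\sum_{j=1}^kb^{-j}\le\frac1{71}.$$
The expected number of points in an epoch is $k/Z$.

Start a new epoch as long as fewer than $n/2$ points have appeared. Since $b^k\le n/2$, the epochs present between $n/2$ and $n$ points. Pad the input to length $n$ with further points from the last range $[R,2R]$.

**One epoch.** Fix the input before an epoch. Consider the continuation in which this epoch runs for all $k$ phases and is then padded within $[R,2R]$. Its optimum is at most $2R$. Insertions never decrease the cost, so the expected cost after phase $k$ is at most $2cR$. We draw two consequences.

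First, call a maximal sequence of points of this epoch that are consecutive in the array order a *run*. Let $u$ be the number of runs after phase $k$. The number of runs never decreases during the epoch. Points of earlier epochs are smaller than $R/2$, so the cost is at least $(u-1)R$. Hence
$$\mathbb E u\le2c+1\le k/16+1.\tag{5}$$

Second, call a gap *new* if both of its endpoints belong to this epoch. Call phase $j$ *dense* if there are at least $b^j/2$ short new gaps at its end. Let $\Delta$ be the number of dense phases.

After each dense phase, mark all short new gaps that are not contained in a previously marked gap. At most $2b^{j-1}$ gaps are marked before phase $j$. Being short, they contain at most $2Db^{j-1}=b^j/4$ of the gaps present after phase $j$. So a dense phase $j$ marks at least $b^j/4$ gaps, and the values at the ends of each differ by at least $R/b^j$.

The marked gaps have disjoint interiors. By the triangle inequality, the cost after phase $k$ is at least $\Delta R/4$. Hence
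$$\mathbb E\Delta\le8c\le k/4.\tag{6}$$

**Counting long gaps.** After phase $j$ there are at least $b^j-u$ new gaps. If the phase is not dense, at least $b^j/2-u$ of them are long. At most $u$ gaps from before the epoch have been destroyed, since each destroyed gap contains a run. The net increase in the number of long gaps since the start of the epoch is therefore at least
$$\frac{b^j}{2}\,\mathbf 1[\text{phase }j\text{ is not dense}]-2u.$$

The algorithm is online and $J$ is independent of its random choices. So the actual epoch is distributed as the full epoch truncated after phase $J$. By (5) and (6), the expected increase in the number of long gaps during the actual epoch is at least
$$\frac{k-\mathbb E\Delta}{2Z}-2\,\mathbb Eu\ \ge\ \frac{3k}{8Z}-\frac k8-2\ \ge\ \frac{k}{4Z}.$$
This is one quarter of the expected number of points in the epoch, whatever the preceding input was. Summing over epochs, the expected number of long gaps before padding is at least $\frac14\cdot\frac n2=n/8$. This is a contradiction. ∎

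## 6. Remaining questions

Our constant in the insertion model is very large, and the best possible constant is unknown. In the array model, a gap remains between $\Omega(1/\varepsilon)$ and $O(1/\varepsilon^3)$ for $m=n^{1+\varepsilon}$. Finally, Theorem 4 relies on $\mathrm{opt}$ being unknown. When it is known, $O(n\log^2n)$ cells give a constant ratio on the line [6], and we do not know whether $n^{1+o(1)}$ cells suffice in general metrics.
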